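\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}

\title[Cylindrical tangent cones without strict minimality]{Uniqueness of Cylindrical Tangent Cones $C\times\bR$\\ without Strict Minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
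We prove that a tangent cone $C\times\bR$ of an area-minimizing hypersurface in $\bR^9$ is unique unless $C$ carries a sign-changing Jacobi field of degree $0$, $-1$ or $-2$ that is not a translation. The cone $C$ need not be strictly minimizing, strictly stable or integrable. We also prove, with no hypothesis on the cone, that every entire minimal graph in $\bR^9$ has a unique tangent cone at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Rescaling an area-minimizing hypersurface at a singular point, or at infinity, produces minimal cones along subsequences. It is a basic question whether different subsequences can produce different cones. They cannot if one of the cones has a smooth link, by the theorems of Allard--Almgren \cite{AA} and Simon \cite{Si83}. The question is therefore first open in $\bR^9$, where the simplest remaining cones are the cylinders $C\times\bR$ over minimizing cones $C\subset\bR^8$.

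Simon \cite{Si94} obtained uniqueness for cylinders over cones that are strictly stable and strictly minimizing in the sense of \cite{HS} and whose Jacobi fields satisfy conditions of non-resonance and integrability. The two minimizing quadratic cones in $\bR^8$ fall outside his theorem. They were treated by Sz\'ekelyhidi \cite{Sz} for $C_{3,3}$ and by Firester--Tsiamis--Wang \cite{FTW} for $C_{2,4}$. Huang--Zhao \cite{HZ} extended both results to every Euclidean factor and to tangent cones at infinity; see also \cite{U33}. For tangent flows of smooth mean curvature flows, Fang--Han \cite{FH} dispensed with integrability, assuming non-resonance, strict stability, and a Liouville theorem that takes the place of strict minimality.

In each of these works the strictness hypotheses are what controls the hypersurface near the singular axis, and a general minimizing cone in $\bR^8$ is not known to satisfy them. We show that in $\bR^9$ they are not needed. Call a minimizing cone $C\subset\bR^8$ \emph{non-resonant} if every sign-changing Jacobi field on $C\setminus\{0\}$ that is homogeneous of degree $0$, $-1$ or $-2$ comes from a translation. This only asks the operator $\Delta+|A|^2$ on the link to have no additional eigenfunctions at the three values $0$, $4$ and $6$.

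\begin{theorem}\label{thm:main}
Let $C\subset\bR^8$ be a non-resonant area-minimizing cone. If $C\times\bR$ is a tangent cone of an area-minimizing hypersurface in $\bR^9$, at a point or at infinity, then there is no other tangent cone there.
\end{theorem}

The quadratic cones are non-resonant in this sense, and for them we quote \cite{Sz,FTW,HZ}. Our proof covers all the others. For graphs, the spectral condition can be dropped too.

\begin{theorem}\label{thm:graph}
Every entire minimal graph in $\bR^9$ has a unique tangent cone at infinity. The same holds for an entire minimal graph in $\bR^{n+1}$ if one of its tangent cones at infinity is a vertical cylinder $C\times\bR$ with $C\setminus\{0\}$ smooth.
\end{theorem}

Simon \cite{Si89} proved this under strictness assumptions on $C$. We do not settle the resonant case of Theorem~\ref{thm:main}, nor the classification of minimizing cones in $\bR^8$. The only singular examples known there are $C_{3,3}$ and $C_{2,4}$, and the point of both theorems is that they hold whatever the other cones may be.

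The proof uses no barriers and no comparison surfaces. We work with the axial component $\psi$ of the normal, which is an exact Jacobi field on the hypersurface itself. The main step, Proposition~\ref{prop:tilt}, bounds $\psi$ by the drop in density. It has two new ingredients. Lemma~\ref{lem:noncon} is a non-concentration estimate valid for \emph{every} minimizing hypersurface in $\bR^9$. It is weaker than the estimates of \cite{Si94,Sz} and allows blow-ups of $\psi$ to have the strong singularity along the axis that strict minimality would exclude. Lemma~\ref{lem:linear} shows that such a blow-up would make the hypersurface unstable, by testing the second variation with its third axial derivative. This works exactly when $C$ is not quadratic. A slicing argument in the spirit of \cite{Si95} then reduces the problem to the \L{}ojasiewicz--Simon inequality on the smooth link of $C$.

\section{Main Results}

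We write $X=(x,z)\in\bR^n\times\bR$, $r=|x|$ and $\rho=|X|$, and let $e$ be the unit vector in the $z$-direction. An area-minimizing hypersurface $M$ is the boundary of a set of locally least perimeter, so all multiplicities are one. We use freely the compactness and regularity theory of such hypersurfaces \cite{Gi}, and the fact that the regular part of an entire one is connected \cite{BG}. Minimizing cones in $\bR^8$ have smooth connected links. The letters $\Lambda$ and $c$ denote positive constants that may change from line to line.

Let $\nu$ be the unit normal of $M$ and $A=D\nu$. We set
\[
\psi=e\cdot\nu,\qquad \omega=X\cdot\nu,\qquad h=x\cdot\nu=\omega-z\psi .
\]
The functions $\psi$ and $\omega$ are Jacobi fields, that is, they are annihilated by $\Delta+|A|^2$. Their gradients are $\nabla\psi=Ae^T$ and $\nabla\omega=AX^T$, so the symmetry of $A$ gives
\begin{equation}\label{eq:gradients}
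X^T\cdot\nabla\psi=e^T\cdot\nabla\omega,\qquad
e^T\cdot\nabla h=x^T\cdot\nabla\psi-|e^T|^2\psi .
\end{equation}

If $M$ is minimizing in a ball $B$, stability provides a positive Jacobi field $u$ on $\reg M\cap B$, as in \cite{FS}. For any bounded Jacobi field $f$ and any Lipschitz function $\eta$ with compact support in $B$,
\begin{equation}\label{eq:ground}
\int_M u^2\,|\nabla(\eta f/u)|^2\le\int_M f^2|\nabla\eta|^2 .
\end{equation}
Indeed, $\dv(u^2\nabla(f/u))=0$, and multiplying by $\eta^2f/u$ gives equality when $\eta$ vanishes near the singular set. That set has zero capacity, so Fatou's lemma gives \eqref{eq:ground} in general.

Let $C\subset\bR^8$ be a non-flat minimizing cone with link $\Sigma$. Let $\phi_j$ be an orthonormal basis of eigenfunctions of $-\Delta_\Sigma-|A_\Sigma|^2$, with eigenvalues $\mu_1<\mu_2\le\cdots$ and $\phi_1>0$. Stability gives $\mu_1\ge-\frac{25}4$, and $r^\gamma\phi_j$ is a Jacobi field exactly when
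\[
\gamma=-\tfrac52\pm\kappa_j,\qquad \kappa_j=\sqrt{\tfrac{25}4+\mu_j}.
\]
Simons \cite{Ss} showed that $\mu_1\le-6$, and equality holds only for products of two spheres \cite{Pe}. Hence
\begin{equation}\label{eq:kappa}
0\le\kappa_1\le\tfrac12,\qquad\text{and}\qquad \kappa_1<\tfrac12\ \text{ unless $C$ is quadratic.}
\end{equation}
The same dichotomy is used for generic regularity in \cite{CMSW}.

In any dimension, put $M_\lambda=\lambda^{-1}M$, $\zeta=(1-\rho^2)_+^4$ and $\zeta_1=8(1-\rho^2)_+^3$, so that $D\zeta=-\zeta_1X$. We measure the density, the tilt, and the failure to be a cone by
\[
W(M)=\int_M\zeta,\qquad T(M)=\int_M\zeta\psi^2,\qquad \mathcal D(M)=\int_{M\cap B_4}\omega^2 .
\]
For $F\in C^1_c$, the first variation formula for the field $FX$ gives
\begin{equation}\label{eq:scaling}
\lambda\frac{d}{d\lambda}\int_{M_\lambda}F=-\int_{M_\lambda}\omega\,D_\nu F,
\qquad\text{and in particular}\qquad
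\lambda\frac d{d\lambda}W(M_\lambda)=\int_{M_\lambda}\zeta_1\omega^2 .
\end{equation}
We first observe that the tilt of an approximate cone is approximately scale invariant.

\begin{lemma}\label{lem:doubling}
Let $M$ be area-minimizing in $B_5\subset\bR^{n+1}$ and let $\lambda_0\in(0,1)$. Then
\[
T(M_\lambda)\le2\,T(M)+\Lambda(n,\lambda_0)\,\mathcal D(M)\qquad\text{for all }\lambda\in[\lambda_0,4].
\]
\end{lemma}

\begin{proof}
Write $\mathcal D=\mathcal D(M)$ and let $T^*$ be the supremum of $T(M_\lambda)$ over $[\lambda_0,4]$. The first variation formula for the field $\zeta ze$ reads
\[
T(M_\lambda)=\int_{M_\lambda}F+\int_{M_\lambda}\zeta_1z\psi\omega,\qquad F:=\zeta-\zeta_1z^2 .
\]
Since $\zeta_1\le8\sqrt\zeta$, the last integral is at most $\Lambda\sqrt{T^*\mathcal D}$ in absolute value. Also $|D_\nu F|\le\Lambda(|\omega|+\sqrt\zeta\,|\psi|)$, so \eqref{eq:scaling} bounds the $\lambda$-derivative of $\int_{M_\lambda}F$ by $\Lambda(\mathcal D+\sqrt{T^*\mathcal D})$. Therefore $T^*\le T(M)+\Lambda\sqrt{T^*\mathcal D}+\Lambda\mathcal D$, and Young's inequality finishes the proof.
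\end{proof}

The next estimate does not require $M$ to be close to any cone. It rests on \eqref{eq:kappa}: a positive Jacobi field on a singular minimizing cone in $\bR^8$ cannot decay faster than $r^{-3}$, and $r^{-3}$ is locally square integrable in dimension seven.

\begin{lemma}\label{lem:noncon}
There is an absolute constant $\Lambda$ such that every area-minimizing hypersurface $M$ in $B_3\subset\bR^9$ satisfies, for $0<s\le1$,
\[
\int_{M\cap\{r\le s,\ |z|\le1\}}h^2\le\Lambda s^{1/2}E^2,\qquad E^2:=\int_{M\cap B_3}(\psi^2+\omega^2).
\]
\end{lemma}

\begin{proof}
If $E=0$ then $h=0$, so assume $E>0$. Let $u$ be a positive Jacobi field on $\reg M\cap B_3$. We have $u\nabla(h/u)=u\nabla(\omega/u)-zu\nabla(\psi/u)-\psi e^T$. Applying \eqref{eq:ground} to $\omega$ and $\psi$, with $\eta=1$ on $B_2$, we obtain
\begin{equation}\label{eq:carleson}
\int_{M\cap B_2}\Big(\psi^2+u^2|\nabla(h/u)|^2\Big)\le\Lambda E^2 .
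\end{equation}
Let $S_s=\{s\le r\le2s,\ |z|\le s\}$. For $|z_0|\le1$ and $0<s\le\frac12$, define the scale invariant quantity
\[
H(s,z_0)^2=s^{-10}\int_{M\cap(S_s+z_0e)}h^2 .
\]
It is bounded by an absolute constant, because $|h|\le r$. We claim that
\begin{equation}\label{eq:shell}
H(s,z_0)\le\Lambda s^{-17/4}E .
\end{equation}
Granting this, we cover $\{s\le r\le2s,\ |z|\le1\}$ by $\Lambda s^{-1}$ translates of $S_s$ and find that the integral of $h^2$ over this set is at most $\Lambda s^{9-17/2}E^2$. The lemma follows by summing over dyadic $s$.

Suppose that \eqref{eq:shell} fails. Then there are $M_i$ and $z_i$ with $\sup_ss^{17/4}H_i(s,z_i)/E_i\to\infty$. Choose $s_i$ attaining at least half of this supremum, and put $\ve_i=H_i(s_i,z_i)$. Since $H_i\le\Lambda s^{-5}E_i$, we have $s_i\to0$. On $N_i=s_i^{-1}(M_i-z_ie)$, for fixed $t>0$ and large $i$,
\begin{equation}\label{eq:selected}
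\int_{N_i\cap S_1}h^2=\ve_i^2,\qquad \int_{N_i\cap S_t}h^2\le4t^{3/2}\ve_i^2 .
\end{equation}
Moreover $s_i^{-8}E_i^2=o(\ve_i^2)$. Writing $u_i$ for the rescaled positive Jacobi fields, \eqref{eq:carleson} gives
\begin{equation}\label{eq:negligible}
\int_{N_i\cap B_R}\Big(\psi^2+u_i^2|\nabla(h/u_i)|^2\Big)=o(\ve_i^2)\qquad\text{for every }R .
\end{equation}
The $N_i$ meet $S_1$, so a subsequence converges to a nonempty entire minimizer $N$. By \eqref{eq:negligible}, $\psi=0$ on $N$. Thus $N=N_0\times\bR$ with $N_0$ minimizing in $\bR^8$. After multiplying $u_i$ by constants, the Harnack inequality lets us assume that $u_i$ converges smoothly on $\reg N$ to a positive Jacobi field $u$.

We next show that a subsequence of $h/\ve_i$ converges in $L^2_{\rm loc}(\reg N)$ to a \emph{nonzero} multiple of $u$. If $\ve_i\to\ve>0$, then $h\not\equiv0$ on $N$ by \eqref{eq:selected} and varifold convergence, while $h/u$ is constant by \eqref{eq:negligible}. If $\ve_i\to0$, then \eqref{eq:selected} shows that $x\cdot\nu=0$ on $N_0$. So $N_0$ is a cone, and $N\cap S_1$ is a compact subset of $\reg N$ of positive measure. By \eqref{eq:selected}, \eqref{eq:negligible} and the Poincar\'e inequality, $h/(\ve_iu_i)$ subconverges in $L^2_{\rm loc}(\reg N)$ to a constant. The equality in \eqref{eq:selected} shows that this constant is not zero.

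By \eqref{eq:negligible} and interior estimates, $\psi/\ve_i\to0$ in $C^1_{\rm loc}(\reg N)$. The second identity in \eqref{eq:gradients} now shows that $u$ does not depend on $z$. It is thus a positive Jacobi field on $\reg N_0$, and \eqref{eq:selected} gives
\begin{equation}\label{eq:fast}
\int_{N_0\cap\{t<r<2t\}}u^2\le\Lambda t^{1/2}\qquad\text{for all }t>0 .
\end{equation}
If $N_0$ is a hyperplane, then $u$ is a positive harmonic function, hence a constant, which contradicts \eqref{eq:fast}.

Otherwise all tangent cones of $N_0$ at infinity are non-flat and have smooth connected links. The Harnack inequality and \eqref{eq:fast} then give $U(t):=\sup_{N_0\cap\{r=t\}}u\le\Lambda t^{-13/4}$ for large $t$. Let $t_j$ maximize $t^{16/5}U(t)$ on $[j,\infty)$. The functions $u(t_j\,\cdot)/U(t_j)$ subconverge to a positive Jacobi field $\hat u$ on a non-flat minimizing cone, with $\hat u\le r^{-16/5}$ for $r\ge1$. The component of $\hat u$ along the first eigenfunction of the link of this cone is positive. It is a combination of $r^{-5/2\pm\kappa_1}$, or of $r^{-5/2}$ and $r^{-5/2}\log r$ if $\kappa_1=0$. Since $\kappa_1\le\frac12$, it cannot be $O(r^{-16/5})$. This contradiction proves \eqref{eq:shell}.
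\end{proof}

We now classify the Jacobi fields that can arise by blowing up $\psi$. Inequality \eqref{eq:ground} will pass to the limit, and it is the only information about the axis that we keep.

\begin{lemma}\label{lem:linear}
Let $C\subset\bR^8$ be a non-resonant minimizing cone that is neither flat nor quadratic, and let $\bC=C\times\bR$. Let $v\in L^2(\bC\cap B_1)$ be a Jacobi field on $\reg\bC$ that is homogeneous of degree zero and satisfies $\int_\bC\zeta v\,\nu=0$. Suppose that there is a positive Jacobi field $u$ on $\reg\bC\cap B_1$ such that
\begin{equation}\label{eq:limitground}
\int_\bC u^2|\nabla(\eta v/u)|^2\le\int_\bC v^2|\nabla\eta|^2
\end{equation}
for all Lipschitz functions $\eta$ with compact support in $B_1$. Then $v=0$.
\end{lemma}

\begin{proof}
Write $(r,z)=\rho(\sin\vt,\cos\vt)$ with $\vt\in(0,\pi)$. The measure on $\bC$ is $\rho^7\sin^6\vt\,d\rho\,d\vt\,d\Sigma$. We expand $v=\sum_jf_j(\vt)\phi_j$, where $f_j\in L^2(\sin^6\vt\,d\vt)$ solves
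\begin{equation}\label{eq:ode}
f_j''+6\cot\vt\,f_j'-\frac{\mu_j}{\sin^2\vt}f_j=0 .
\end{equation}
Call $f_j$ \emph{regular} at an endpoint if it is $O((\sin\vt)^{\gamma})$ there, where $\gamma=-\frac52+\kappa_j$. If $f_j\ne0$ is regular at both endpoints, then $f_j=(\sin\vt)^\gamma y(\cos\vt)$, where $y$ is smooth on $[-1,1]$ and
\[
(1-s^2)y''-(2\gamma+7)sy'-\gamma(\gamma+6)y=0 .
\]
So $y$ is a Gegenbauer polynomial, of degree $l$ say, and its leading coefficient gives $(l+\gamma)(l+\gamma+6)=0$. As $\gamma\ge-\frac52$, we conclude that
\begin{equation}\label{eq:resonance}
f_j\ne0\text{ is regular at both endpoints}\quad\Longrightarrow\quad-\tfrac52+\kappa_j\in\{0,-1,-2\}.
\end{equation}

We first show that $f_j$ is regular at both endpoints when $j\ge2$. By symmetry it suffices to consider $\vt=0$. Fix $z\in[\frac14,\frac12]$ and a small $r$, and regard $u$ and $v$ as functions on $\Sigma$. The scale invariant Harnack inequality gives $\sup_\Sigma u\le\Lambda\inf_\Sigma u$. By the Poincar\'e inequality on $\Sigma$, there is a number $a$ with
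\[
\|v-au\|_{L^2(\Sigma)}\le\Lambda r\,\|u\nabla(v/u)\|_{L^2(\Sigma)} .
\]
Pairing with $\phi_1>0$ shows that $\|au\|_{L^2(\Sigma)}\le\Lambda(|f_1|+\|v-au\|_{L^2(\Sigma)})$. Therefore
\[
|f_j|\le\|v\|_{L^2(\Sigma)}\le\Lambda|f_1|+\Lambda r\,\|u\nabla(v/u)\|_{L^2(\Sigma)} .
\]
If $f_j$ is not regular, then $|f_j|\ge cr^{-5/2-\kappa_j}$, whereas $|f_1|\le\Lambda r^{-5/2-\kappa_1}|\log r|$. Since $\kappa_j>\kappa_1$, this forces $\|u\nabla(v/u)\|^2_{L^2(\Sigma)}\ge cr^{-7}$ for small $r$. That is not integrable against $r^6\,dr\,dz$, contradicting \eqref{eq:limitground}.

The functions $\phi_j$ with $j\ge2$ change sign. By \eqref{eq:resonance} and non-resonance, $v-f_1\phi_1=a\cdot\nu$ for some $a\in\bR^8$. Translation fields are orthogonal to $\phi_1$ on $\Sigma$, so the hypothesis $\int\zeta v\,\nu=0$ gives $a\cdot\nu=0$. Thus $v=f\phi_1$ with $f=f_1$. Write $\kappa=\kappa_1\in[0,\frac12)$ and suppose that $f\ne0$. By \eqref{eq:resonance}, $f$ fails to be regular at one endpoint at least.

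We now turn \eqref{eq:limitground} into a one-dimensional inequality. Take $\tau>0$ so small that $f$ has no zero in $(0,\tau]\cup[\pi-\tau,\pi)$. Let $G$ be smooth on $[\tau,\pi-\tau]$, and extend it continuously to each of the two remaining intervals as a constant multiple of $f$. Let $\Omega=\bC\cap\{\tau<\vt<\pi-\tau\}$ and $\cQ(F)=\int_\Omega(|\nabla F|^2-|A|^2F^2)$. For $\chi\in C_c^\infty(0,1)$, put $F=\chi(\rho)G(\vt)\phi_1$. Choose $\eta=\chi(\rho)b(\vt)$, with $b$ Lipschitz and constant on each of the two end intervals, so that $F=\eta v$ outside $\Omega$. Then $F-\eta v$ has compact support in $\reg\bC$. Integrating by parts, first with the equation of $u$ and then with that of $v$, we get
\begin{align*}
0\le\int_\bC u^2|\nabla(F/u)|^2
&=\int_\bC u^2|\nabla(\eta v/u)|^2+\cQ(F)-\cQ(\eta v)\\
&\le\int_{\bC\setminus\Omega}v^2|\nabla\eta|^2+\cQ(F)-\int_{\partial\Omega}\eta^2v\,\partial_{\mathbf n}v ,
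\end{align*}
where $\mathbf n$ is the outer conormal of $\Omega$ and we used \eqref{eq:limitground}. By the sharp Hardy inequality, the ratio of $\int\chi'^2\rho^7d\rho$ to $\int\chi^2\rho^5d\rho$ can be made arbitrarily close to $9$. Separating variables, we arrive at
\begin{equation}\label{eq:1d}
0\le9\int_0^\pi G^2\sin^6\vt\,d\vt+\int_\tau^{\pi-\tau}\Big(G'^2+\frac{\mu_1G^2}{\sin^2\vt}\Big)\sin^6\vt\,d\vt-\Big[G^2\frac{f'}f\sin^6\vt\Big]_\tau^{\pi-\tau}.
\end{equation}

The critical degree of homogeneity for this inequality is $-3$, and $\partial_z^3v$ is a Jacobi field of exactly that degree. Define $g$ by $\partial_z^3v=\rho^{-3}g(\vt)\phi_1$, so that
\begin{equation}\label{eq:g}
g''+6\cot\vt\,g'-\frac{\mu_1}{\sin^2\vt}g=9g .
\end{equation}
We take $G=g$ on $[\tau,\pi-\tau]$. The expansions below show that $g/f$ stays bounded at the endpoints, so the end intervals contribute $o(1)$ to the first integral in \eqref{eq:1d} as $\tau\to0$. Integrating by parts, we obtain
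\begin{equation}\label{eq:boundary}
0\le\liminf_{\tau\to0}\big(\mathcal B(\tau)-\mathcal B(\pi-\tau)\big),\qquad
\mathcal B:=\frac gf\,(gf'-g'f)\sin^6\vt .
\end{equation}
To evaluate the limit, we expand $f$ at each endpoint in a Frobenius series in $t=r/|z|$. The exponents increase in steps of two, and the series may be differentiated term by term. We use $\partial_z^3z^s=P(s)z^{s-3}$, where $P(s)=s(s-1)(s-2)$. Subscripts $0$ and $\pi$ indicate the endpoint to which a coefficient belongs. The sign $\pm$ below is that of $z$; it does not affect $\mathcal B$.

Suppose first that $0<\kappa<\frac12$. Since $P$ is positive and increasing on $(2,\infty)$, the numbers $p=P(\frac52+\kappa)$ and $q=P(\frac52-\kappa)$ satisfy $p>q>0$. At each endpoint,
\[
f=t^{-\frac52-\kappa}\big(\beta+\alpha t^{2\kappa}+O(t^2)\big),\qquad
\pm g=t^{-\frac52-\kappa}\big(p\beta+q\alpha t^{2\kappa}+O(t^2)\big),
\]
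with $(\alpha,\beta)\ne(0,0)$. In particular $g\ne0$. As $\vt\to0$, we have $(gf'-g'f)\sin^6\vt\to2\kappa(p-q)\alpha_0\beta_0$, while $g/f$ tends to $p$ if $\beta_0\ne0$ and to $q$ if $\beta_0=0$. Treating $\vt=\pi$ in the same way, \eqref{eq:boundary} becomes
\[
0\le2\kappa p(p-q)(\alpha_0\beta_0+\alpha_\pi\beta_\pi).
\]
On the other hand, let $w=(\sin\vt)^{5/2+\kappa}g$ and $\sigma=(\sin\vt)^{1-2\kappa}$. Then \eqref{eq:g} reads $(\sigma w')'=(\frac12-\kappa)^2\sigma w$, and so
\[
0<\int_0^\pi\Big(w'^2+(\tfrac12-\kappa)^2w^2\Big)\sigma\,d\vt=\big[\sigma ww'\big]_0^\pi=-2\kappa pq\,(\alpha_0\beta_0+\alpha_\pi\beta_\pi).
\]
These two inequalities contradict each other.

Suppose finally that $\kappa=0$, and let $p=P(\frac52)=\frac{15}8$ and $p_1=P'(\frac52)=\frac{23}4$. At each endpoint,
\[
f=t^{-\frac52}\big(\beta\log\tfrac1t+\alpha+O(t^2|\log t|)\big),\qquad
\pm g=pf+t^{-\frac52}\big(p_1\beta+O(t^2|\log t|)\big).
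\]
Now \eqref{eq:boundary} becomes $0\le-pp_1(\beta_0^2+\beta_\pi^2)$. Hence $f$ is regular at both endpoints, which we have already excluded.
\end{proof}

\begin{remark}
For a quadratic cone we have $\kappa_1=\frac12$ and $q=P(2)=0$, and the lemma is false. A counterexample is $v=3z^2r^{-2}-1$, the axial derivative of the non-integrable Jacobi field $z^3r^{-2}-z$ studied in \cite{Sz,FTW}. The argument above therefore complements theirs and does not replace it.
\end{remark}

Together, the three lemmas show that an approximate cone near $C\times\bR$ is, to the same accuracy, an approximate cylinder.

\begin{proposition}\label{prop:tilt}
Let $C$ be as in Lemma~\ref{lem:linear}, and let $M_i$ be area-minimizing hypersurfaces in $B_5\subset\bR^9$ that converge to $\bC=C\times\bR$. After applying to $M_i$ rotations that tend to the identity, there is $\Lambda$ such that
\[
\int_{M_i\cap B_3}\psi^2\le\Lambda\,\mathcal D(M_i)\qquad\text{for all large }i .
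\]
\end{proposition}

\begin{proof}
The kernel of the quadratic form $a\mapsto\int_\bC\zeta(a\cdot\nu)^2$ on $\bR^9$ is $\bR e$, because $C$ has an isolated singularity. We may thus rotate $M_i$, by rotations tending to the identity, so that $e$ is a lowest eigenvector of the corresponding form on $M_i$. Then
\begin{equation}\label{eq:orth}
\int_{M_i}\zeta\psi\,(a\cdot\nu)=0\qquad\text{for all }a\perp e .
\end{equation}
Suppose that the conclusion fails along a subsequence, and put $\tau_i^2=T(M_i)$. Lemma~\ref{lem:doubling} with $\lambda=4$ gives $\int_{M_i\cap B_3}\psi^2\le\Lambda(\tau_i^2+\mathcal D(M_i))$. Hence $\tau_i>0$, $\mathcal D(M_i)=o(\tau_i^2)$, and the Jacobi fields $v_i=\psi/\tau_i$ are bounded in $L^2(M_i\cap B_3)$. They subconverge smoothly away from the axis to a Jacobi field $v\in L^2(\bC\cap B_3)$. Likewise $\omega/\tau_i\to0$ smoothly away from the axis. By the first identity in \eqref{eq:gradients}, $v$ is homogeneous of degree zero.

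No mass is lost at the axis. Fix $0<s<\lambda<\frac14$. Lemma~\ref{lem:doubling} at scale $4\lambda$ gives $\limsup_i\int_{M_i\cap B_{2\lambda}}v_i^2\le\Lambda\lambda^8$, with $\Lambda$ independent of $\lambda$. Where $|z|\ge\lambda$ we have $\psi^2\le2\lambda^{-2}(h^2+\omega^2)$, and Lemma~\ref{lem:noncon} applies. Altogether,
\[
\limsup_{i\to\infty}\int_{M_i\cap B_1\cap\{r\le s\}}v_i^2\le\Lambda\lambda^8+\Lambda\lambda^{-2}s^{1/2},
\]
which is arbitrarily small if we choose first $\lambda$ and then $s$. It follows that $\int_\bC\zeta v^2=1$, and \eqref{eq:orth} gives $\int_\bC\zeta v\,\nu=0$.

Suitably normalized positive Jacobi fields on $\reg M_i\cap B_3$ subconverge to a positive Jacobi field $u$ on $\reg\bC\cap B_3$. We pass to the limit in \eqref{eq:ground} with $f=v_i$ and $\eta\in C_c^1(B_1)$, using Fatou's lemma on the left and the absence of concentration on the right. This gives \eqref{eq:limitground} for such $\eta$, and for Lipschitz $\eta$ by approximation. Lemma~\ref{lem:linear} now gives $v=0$, a contradiction.
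\end{proof}

It remains to control the density by the tilt. The following inequality holds in every dimension and needs no condition on Jacobi fields. The idea of applying the \L{}ojasiewicz inequality slice by slice is due to Simon \cite{Si95}. We use his theorem \cite{Si83} in this form: for a closed minimal hypersurface $\Sigma\subset\bS^{n-1}$ there are $\delta\in(0,\frac12)$ and $\Lambda$ such that every hypersurface $\Gamma$ sufficiently $C^3$-close to $\Sigma$, with mean curvature $H_\Gamma$, satisfies
\begin{equation}\label{eq:LS}
|\Area(\Gamma)-\Area(\Sigma)|^{1-\delta}\le\Lambda\|H_\Gamma\|_{L^2(\Gamma)} .
\end{equation}

\begin{proposition}\label{prop:loj}
Let $C\subset\bR^n$ be a minimizing cone with smooth link $\Sigma$, and let $M_i$ be area-minimizing hypersurfaces in $B_2\subset\bR^{n+1}$ that converge to $\bC=C\times\bR$. Then, for large $i$,
\[
|W(M_i)-W(\bC)|^{2(1-\delta)}\le\Lambda\int_{M_i\cap B_2}(\psi^2+\omega^2).
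\]
\end{proposition}

\begin{proof}
Write $M=M_i$ and let $E^2$ be the integral on the right, which is bounded. Fix $\chi\in C_c^\infty(\frac12,1)$ with $\int\chi(r)r^{n-2}dr=1$. Regarding $\zeta$ as a function of $(r,z)$, set
\[
\tilde\zeta(r,z)=\chi(r)\int_0^\infty\zeta(s,z)s^{n-2}ds,\qquad
Y(r,z)=\int_0^1(\zeta-\tilde\zeta)(tr,z)\,t^{n-2}dt .
\]
Then $Y$ is supported in $\{r\le1,\ |z|\le1\}$ and satisfies $|Y_r|\le\Lambda r$ and $(n-1)Y+rY_r=\zeta-\tilde\zeta$. We compute
\[
\dv_M(Yx)=\zeta-\tilde\zeta+Y\psi^2-r^{-1}Y_rh^2-Y_zh\psi .
\]
Stationarity therefore gives $|W(M)-\int_M\tilde\zeta|\le\Lambda E^2$.

The convergence to $\bC$ is smooth near the support of $\tilde\zeta$. There the slices $\Gamma_{r,z}=\{\xi\in\bS^{n-1}:(r\xi,z)\in M\}$ are smoothly close to $\Sigma$, and the map $(r,z)$ has Jacobian $J=(1-r^{-2}h^2-\psi^2)^{1/2}$ on $M$. Replacing $\tilde\zeta$ by $\tilde\zeta J$ changes the integral by $O(E^2)$. The coarea formula then yields
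\begin{equation}\label{eq:slices}
W(M)-W(\bC)=\iint\tilde\zeta\,r^{n-2}\big(\Area(\Gamma_{r,z})-\Area(\Sigma)\big)\,dr\,dz+O(E^2).
\end{equation}
The unit normal of $\Gamma=\Gamma_{r,z}$ in the sphere is $J^{-1}(\nu-r^{-2}hx-\psi e)$, so that
\[
H_\Gamma=rJ^{-1}\big(\operatorname{tr}_{T\Gamma}A-(n-2)r^{-2}h\big).
\]
The orthogonal complement of $T\Gamma$ in $TM$ is spanned by the almost orthonormal vectors $x^T/r$ and $e^T$. Since $\operatorname{tr}A=0$, $Ae^T=\nabla\psi$ and $Ax^T=\nabla\omega-z\nabla\psi$, interior estimates for the Jacobi fields $\psi$ and $\omega$ give
\[
|H_\Gamma|\le\Lambda(|\nabla\psi|+|\nabla\omega|+|h|)\le\Lambda E .
\]
We conclude by inserting \eqref{eq:LS} into \eqref{eq:slices} and noting that $E^2\le\Lambda E^{1/(1-\delta)}$.
\end{proof}

On a cone we have $\omega=0$, so the two propositions have the following consequence.

\begin{corollary}
Let $C$ be as in Lemma~\ref{lem:linear}. Every area-minimizing cone in $\bR^9$ that is sufficiently close to $C\times\bR$ splits off a line and has the same density as $C$.
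\end{corollary}

We can now sum over scales, following the scheme of \cite{Si83}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $C$ is flat, then $M$ is smooth at the point, or is a hyperplane in the case of a tangent cone at infinity. If $C$ is quadratic, then it is $C_{3,3}$ or $C_{2,4}$, since $C_{1,5}$ is not minimizing \cite{So}. Uniqueness of these two cylinders is proved in \cite{Sz,FTW} at a point and in \cite[Theorem 1.4]{HZ} at infinity. We may thus assume that $C$ is as in Lemma~\ref{lem:linear}.

For a tangent cone at a point, which we take to be $0$, let $M^j=M_{16^{-j}}$. For a tangent cone at infinity, let $M^j=M_{16^j}$. By \eqref{eq:scaling}, the numbers $|W(M^j)-W(\bC)|$ decrease to zero. Fix any $b>0$ and set
\[
\mathcal E_j=|W(M^j)-W(\bC)|+16^{-bj}.
\]
Let $d(M,M')$ be the supremum of $|\int_MF-\int_{M'}F|$ over $F\in C_c^1(B_{1/2})$ with $|DF|\le1$. Integrating \eqref{eq:scaling} and using the Cauchy--Schwarz inequality, we find that
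\begin{equation}\label{eq:drop}
\mathcal D(M_\lambda)+d(M_\lambda,M_{\lambda'})^2\le\Lambda\big(W(M_{16\lambda})-W(M_\lambda)\big)\qquad\text{for }\lambda\le\lambda'\le16\lambda .
\end{equation}

We claim that there are $\ve>0$, $j_0$ and $\Lambda$ such that
\begin{equation}\label{eq:discrete}
\mathcal E_j^{2(1-\delta)}\le\Lambda(\mathcal E_j-\mathcal E_{j+1})\qquad\text{whenever }j\ge j_0\text{ and }d(M^j,\bC)<\ve .
\end{equation}
If not, the ratio of the two sides is unbounded along a sequence $j\to\infty$ with $d(M^j,\bC)\to0$. Every subsequential limit of these $M^j$ is a cone that agrees with $\bC$ in $B_{1/2}$. Hence both $M^j$ and $M^{j+1}$ converge to $\bC$. Let $N^j$ be the one of the two at the smaller scale. Since $W$ and $\mathcal D$ are invariant under rotations, Propositions~\ref{prop:tilt} and~\ref{prop:loj} together with \eqref{eq:drop} give
\[
|W(N^j)-W(\bC)|^{2(1-\delta)}\le\Lambda\,\mathcal D(N^j)\le\Lambda(\mathcal E_j-\mathcal E_{j+1}).
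\]
Also $\mathcal E_j\le|W(N^j)-W(\bC)|+\Lambda(\mathcal E_j-\mathcal E_{j+1})$ and $2(1-\delta)>1$. So the ratio is bounded after all, and \eqref{eq:discrete} holds.

For $j$ as in \eqref{eq:discrete}, inequality \eqref{eq:drop} and the concavity of $s\mapsto s^\delta$ give
\[
d(M^j,M^{j+1})\le\Lambda(\mathcal E_j-\mathcal E_{j+1})^{1/2}\le\Lambda\,\mathcal E_j^{\delta-1}(\mathcal E_j-\mathcal E_{j+1})\le\Lambda_1(\mathcal E_j^\delta-\mathcal E_{j+1}^\delta)
\]
for a fixed $\Lambda_1$. Since $\bC$ is a tangent cone, we can choose $j_1\ge j_0$ so that $d(M^{j_1},\bC)+\Lambda_1\mathcal E_{j_1}^\delta$ is as small as we like, and in particular less than $\ve$. By induction, $d(M^j,\bC)$ is bounded by this quantity for all $j\ge j_1$. Thus $d(M^j,\bC)\to0$, and \eqref{eq:drop} gives the same conclusion at the intermediate scales. Every tangent cone therefore equals $\bC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
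We may assume that the graph $M$ is not a hyperplane and that $0\in M$. Its tangent cones at infinity are then vertical cylinders over non-flat minimizing cones $C\subset\bR^n$; see \cite{Gi,Si89}. When $n=8$ the link of $C$ is smooth, so it suffices to prove the second statement.

We orient $M$ so that $\psi>0$, and claim that for some $b>0$,
\begin{equation}\label{eq:decay}
R^{-n}\int_{M\cap B_R}\psi^2\le\Lambda R^{-b}\qquad\text{for all }R\ge1 .
\end{equation}
Decay estimates of this kind are well known (compare \cite{EH,Si89}); we include a short proof. By the weak Harnack inequality of Bombieri--Giusti \cite{BG}, there is $L=L(n)>1$ such that every superharmonic function $w\ge0$ on $M\cap B_{LR}$ satisfies
\begin{equation}\label{eq:harnack}
R^{-n}\int_{M\cap B_R}w\le\Lambda\inf_{M\cap B_R}w .
\end{equation}
Let $a(R)=\inf_{M\cap B_R}\psi$, and suppose that $a(LR_i)/a(R_i)\to1$ along some sequence $R_i\to\infty$. Applying \eqref{eq:harnack} to $\psi-a(LR_i)$, we find that $\psi/a(R_i)\to1$ in $L^1(M_{R_i}\cap B_1)$. The constant $1$ is then a Jacobi field on the regular part of a tangent cone at infinity. This forces that cone to be flat, which is impossible. Hence $a(LR)\le(1-c)a(R)$ for large $R$, and $a(R)\le\Lambda R^{-b}$ for some $b>0$. Since $\psi^2\le\psi$, \eqref{eq:decay} follows from \eqref{eq:harnack} with $w=\psi$.

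We now repeat the proof of Theorem~\ref{thm:main} at infinity with this value of $b$, using \eqref{eq:decay} in place of Proposition~\ref{prop:tilt}. Along any sequence with $M^j\to\bC$, Proposition~\ref{prop:loj} and \eqref{eq:drop} give
\[
|W(M^j)-W(\bC)|^{2(1-\delta)}\le\Lambda\big(\mathcal D(M^j)+16^{-bj}\big)\le\Lambda(\mathcal E_j-\mathcal E_{j+1}).
\]
This proves \eqref{eq:discrete}, and the rest of the argument is unchanged.
\end{proof}

\end{document}
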